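\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\Spec}{\on{Spec}}
\nc{\Sym}{\on{Sym}}
\nc{\Hom}{\on{Hom}}
\nc{\Tor}{\on{Tor}}
\nc{\ord}{\on{ord}}
\nc{\lct}{\on{lct}}
\nc{\colim}{\operatorname*{colim}}
\nc{\BA}{{\mathbb A}}
\nc{\BG}{{\mathbb G}}
\nc{\CA}{{\mathcal A}}
\nc{\CB}{{\mathcal B}}
\nc{\CL}{{\mathcal L}}
\nc{\CO}{{\mathcal O}}
\nc{\CR}{{\mathcal R}}
\nc{\CV}{{\mathcal V}}
\nc{\CW}{{\mathcal W}}
\nc{\fa}{{\mathfrak a}}
\nc{\fb}{{\mathfrak b}}
\nc{\fg}{{\mathfrak g}}
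\nc{\fm}{{\mathfrak m}}
\nc{\fn}{{\mathfrak n}}
\nc{\fp}{{\mathfrak p}}
\nc{\fq}{{\mathfrak q}}
\nc{\sd}{{\mathsf d}}
\nc{\ppart}{(\!(t)\!)}
\nc{\qqart}{[\![t]\!]}
\nc{\ppars}{(\!(s)\!)}
\nc{\qqars}{[\![s]\!]}

\begin{document}

\title{Derived arcs and loops}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the derived arc space of a variety in characteristic zero is classical
exactly when the variety is a local complete intersection with semi-log canonical
singularities. For every other variety the structure sheaf of the arc space has unbounded
cohomology. This answers, for reduced schemes, a question of Gaitsgory and Rozenblyum.
For loop spaces the same condition is necessary but not sufficient, and classicality does
not pass to open subsets. We also prove that the loop space of a smooth finitely presented
affine D-scheme is classical.
\end{abstract}

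\maketitle

\tableofcontents

\section*{Introduction}

\ssec{What is the question?}

This paper is about when spaces of arcs and loops carry a non-trivial derived structure.

\sssec{}

Let $Z$ be an affine scheme of finite type over a field $k$ of characteristic zero. The rules
$$A\mapsto Z(A\qqart)\quad\text{and}\quad A\mapsto Z(A\ppart)$$
make sense for connective DG algebras $A$. They define a DG scheme $Z\qqart$ and a DG indscheme
$Z\ppart$. Are these really different from the arc and loop spaces of ordinary algebraic
geometry? The answer decides whether the usual categories of sheaves on these spaces
are the ones that derived constructions produce.

\medskip

Gaitsgory and Rozenblyum \cite{GR} proved that the affine Grassmannian and the loop group of an algebraic
group are classical, and that so is $Z\qqart$ for smooth $Z$. They observed that $Z\qqart$ is classical
for the nilpotent cone and is not for the double point, and asked for the general condition
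on $Z$ (\cite[Question 9.2.7]{GR}). They also conjectured that $Z\ppart$ is classical for smooth $Z$
(\cite[Conjecture 9.2.10]{GR}).\footnote{The latter statement is still recorded as unknown in \cite{Hit}.}

\sssec{}

For a local complete intersection (lci), functions on the derived jet schemes form Koszul
complexes, and the question is one of dimensions. These dimensions are controlled by the theorems of
Musta\c{t}\u{a} \cite{Mu1,Mu2} and Ein--Musta\c{t}\u{a} \cite{EM}. In this way Docampo, Miller and
Overton-Walker \cite[Theorem E]{DMO} showed that a reduced lci scheme has classical derived jet schemes if and
only if it is log canonical in the Mather--Jacobian sense.\footnote{Derived arcs of lci schemes were considered
earlier in \cite{Bo}. Theorem 2.1 there is stated for all reduced lci schemes. It needs the log canonical hypothesis,
as the cusp shows.} They raise the problem of what happens without the lci assumption.

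\medskip

Outside the lci case no count of dimensions is available. Resolving the ring of functions on $Z$ takes
infinitely many generators, and functions on the arc space do not form a Noetherian ring.
A priori, higher cohomology present at each finite level could disappear in the limit.

\ssec{What is proved}

\sssec{Arcs}

Our main result is Theorem \ref{t:main}. For a reduced scheme $Z$ of finite type it says the following.

\medskip

\noindent{\it The DG scheme $Z\qqart$ is classical if and only if $Z$ is lci and semi-log canonical.
In all other cases it is not even eventually coconnective.}

\medskip

The new content is that boundedness forces $Z$ to be lci. We prove this in a local form,
Theorem \ref{t:local}: the cohomology is already unbounded at any single non-degenerate arc that passes through
a non-lci point with zero velocity. Removing the degenerate arcs therefore does not help. For example,
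the space of non-degenerate arcs underlying the semi-infinite flag variety of $SL_4$ is not eventually
coconnective. This is in sharp contrast with the affine Grassmannian.

\sssec{The idea of the proof}

We cut the arc space by a slice transversal to the smooth directions at a non-degenerate arc.
Flows of vector fields exhibit the slice as a retract, so it inherits boundedness. (That
such an arc has a finite-dimensional transversal slice is the theme of \cite{GK}.)

\medskip

The homotopy Lie algebra of the slice is a torsion Lie algebra over $k\qqart$. Its elements that are both divisible
by $t$ and killed by $t$ form an abelian ideal. An argument of F\'elix, Halperin, Jacobsson, L\"ofwall and
Thomas \cite{FHJLT} shows that this ideal is finite-dimensional. For an arc with zero velocity, this leaves
room only for a finite cotangent complex.

\sssec{Loops}

If $Z\ppart$ is classical then so is $Z\qqart$. One might expect the converse, but it fails.
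Theorem \ref{t:example} gives a complete intersection whose loop space is classical, and an affine open
subset of it whose loop space is not. So, unlike for arcs, no condition on the singularities
of $Z$ can characterize classical loop spaces.

\sssec{Smooth D-schemes}

On the positive side we treat the smooth D-schemes of Beilinson and Drinfeld \cite{BD}, of which jets of smooth
varieties are the simplest examples. Theorem \ref{t:D} shows that a smooth finitely presented D-algebra
is flat and reduced, and that its cotangent complex sits in degree zero. That is, it is ``very smooth'' in the
language of \cite{BD}. It also shows that its space of solutions on the punctured disc is classical.
The conjecture quoted above is the special case of jets. The tool is Newton's method, whose use for
loop spaces goes back at least to \cite{Dr}.

\sssec{What is not proved}

Theorem \ref{t:main} assumes that $Z$ is lci at its generic points. This covers all reduced schemes, but not all
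schemes. The remaining case would follow from Herzog's conjecture \cite{He} on the homology of the cotangent complex,
since that complex is the weight one part of functions on $Z\qqart$. We neither use nor prove that conjecture.
For loop spaces of singular schemes we obtain a necessary condition and a counterexample, and no criterion.

\ssec{Conventions and notation}

\sssec{}

The ground field $k$ has characteristic $0$. DG algebras are commutative and connective, with
differential $\sd$. We index them homologically and write $\pi_i(A)=H^{-i}(A)$.

\sssec{}

Our terminology for prestacks is that of \cite{GR}. A DG scheme is \emph{classical} if $\pi_i(\CO)=0$ for
$i>0$. A quasi-compact one is \emph{eventually coconnective} if this holds for $i\gg0$.

\medskip

We call a loop space \emph{classical} if it is the left Kan extension of its restriction to classical affine schemes.
Prestacks with this property are closed under colimits and retracts. A DG indscheme is
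\emph{weakly $n$-coconnective} if, for each $i\geq n$, its restriction to $i$-coconnective affine DG schemes is
$n$-coconnective. \emph{Weakly classical} means weakly $0$-coconnective. Our positive results on loops
establish the strong notion and our negative results exclude the weak one.

\section{Models for arcs and loops} \label{s:models}

In this section we write down the DG algebras with which we compute. We then show that
boundedness passes from loops to arcs.

\ssec{Arcs}

\sssec{}

Let $Z=\Spec(R)$, where $R=k[x_1,\dots,x_n]/I$. Choose a resolution
$$\CR=(\Sym(V),\sd)\to R$$
in which $V_0$ is spanned by the $x_a$ and every $V_i$ is finite-dimensional. Fix a homogeneous basis of $V$
containing the $x_a$.

\medskip

Let $\CR_\infty$ be the free graded-commutative algebra on symbols $v_j$, for $v$ in the basis and $j\geq0$.
It has a unique differential for which $v\mapsto v(t):=\sum v_jt^j$ is a map of DG algebras
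$\CR\to\CR_\infty\qqart$. The differential preserves the \emph{weight} grading, in which $v_j$ has weight $j$.
Let $\CR_m$ be the subalgebra generated by the $v_j$ with $j<m$.

\sssec{}

The functors $A\mapsto A\qqart$ and $A\mapsto A[t]/t^m$ are right Quillen functors. Hence
$$Z\qqart=\Spec(\CR_\infty),\qquad Z[t]/t^m=\Spec(\CR_m).$$
These constructions commute with extension of $k$ and with passing to open subsets of $Z$. For non-affine $Z$
they are defined by gluing.

\ssec{Loops}

\sssec{} \label{sss:loops}

Call a function $M$ from the basis of $V$ to the non-negative integers \emph{admissible} if
$M(v)\geq M(v^1)+\dots+M(v^p)$ whenever the monomial $v^1\cdots v^p$ occurs in $\sd v$. By induction
on the degree, every function is bounded above by an admissible one.

\medskip

For admissible $M$ define $\CR^M$ in the same way as $\CR_\infty$, with generators $v_j$ for $j\geq-M(v)$.
In particular $\CR^0=\CR_\infty$. On the level of sets,
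$\Hom(\CR,A\ppart)=\colim_M\Hom(\CR^M,A)$. The functor $A\mapsto A\ppart$ preserves finite limits,
fibrations and quasi-isomorphisms, so it preserves the simplicial frames that compute mapping spaces. Therefore
\begin{equation} \label{e:loops}
Z\ppart\simeq\colim_M\,\Spec(\CR^M).
\end{equation}

\begin{lem} \label{l:prozero}
If $Z\ppart$ is weakly $n$-coconnective and $i>n$, then for every $M$ there is $M'\geq M$ such that
$\pi_i(\CR^{M'})\to\pi_i(\CR^M)$ is zero.
\end{lem}

\begin{proof}
On $i$-coconnective affine DG schemes, $Z\ppart$ coincides with the colimit of the schemes
$\Spec(\tau^{\geq-n}\CR^M)$; see \cite[Sect. 1.2.2]{GR}. So for large $M'$ the map
$\CR^{M'}\to\tau^{\geq-i}\CR^M$ factors through $\tau^{\geq-n}\CR^{M'}$.
\end{proof}

\begin{prop} \label{p:loops to arcs}
If $Z\ppart$ is weakly $n$-coconnective, then $Z\qqart$ is $n$-coconnective.
\end{prop}

\begin{proof}
By Lemma \ref{l:prozero} it is enough to split $\CR^M\to\CR_\infty$ as a map of complexes. We use the
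state--field correspondence familiar from vertex algebras.

The Taylor expansion $v\mapsto v(t+s)$ is a map of DG algebras $\CR\to\CR^M\ppart\qqars$. It is classified by a map
$$Y:\CR_\infty\to\CR^M\ppart,\qquad v_j\mapsto \partial_t^jv(t)/j!.$$
After projection to $\CR_\infty\ppart$, the series $Y(a)$ has no pole and its constant term is $a$.
So the coefficient of $t^0$ in $Y$ is a splitting.
\end{proof}

\section{A digression: homotopy Lie algebras} \label{s:Lie}

For local rings, and for spaces of finite category, the radical of the homotopy Lie algebra is
finite-dimensional by \cite{FHJLT}. We need a version of this for DG algebras. The argument is
the one from that paper, and we give it in the form that we use.

\ssec{The statement}

\sssec{}

Let $A=(\Sym(W),\sd)$ be a semi-free DG algebra, with $\sd W$ contained in the ideal $\fm$ generated by $W$.
We allow $W$ to be infinite-dimensional in each degree. Write $\sd=\sd_1+\sd_2+\cdots$, where
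$\sd_p(W)\subset\Sym^p(W)$.

\medskip

The transpose of $\sd_1$ makes $T(A):=\Hom(W,k)$ into a cochain complex. The transpose of $\sd_2$ is a
pairing $T^i\otimes T^j\to T^{i+j+1}$. With the usual signs it induces the structure of a graded Lie algebra on
$$\fg(A),\qquad \fg^{i+1}(A):=H^i(T(A)).$$
A quasi-isomorphism of such algebras that respects $\fm$ induces a quasi-isomorphism of the complexes $T$,
because the algebras are cofibrant. Comparing quadratic terms shows that it respects the brackets.

\begin{thm} \label{t:ideal}
Assume that $\pi_0(A)=k$, that $\pi_i(A)=0$ for $i>N$, and that each $\fg^i(A)$ is finite-dimensional.
Then every abelian graded ideal of $\fg(A)$ is finite-dimensional.
\end{thm}

\ssec{Proof of Theorem \ref{t:ideal}}

\sssec{Step 0: initial reductions}

Replace $A$ by a minimal model. Then $\sd_1=0$, and $W$ lives in positive degrees and is finite-dimensional in each.
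In particular $\fm^p$ lives in degrees $\geq p$, and $\pi_*(A)$ is finite-dimensional.

\medskip

Put $\fg=\fg(A)$ and $U=U(\fg)$. The algebra $\on{gr}A=(\Sym(W),\sd_2)$ is the
Chevalley--Eilenberg algebra of $\fg$. We will show that $H^*(\fg,U)$ is non-zero, and that an
infinite-dimensional abelian ideal would make it zero. Cohomology is computed with graded cochains.

\sssec{Step 1: a resolution of $k$}

Let $U^\vee$ be the graded dual of $U$, placed in non-negative homological degrees. The dual of the standard
resolution of the $U$-module $k$ is a resolution $\on{gr}A\otimes U^\vee$ of $k$ over $\on{gr}A$. Its differential
$\sd_{\on{gr}}$ maps $U^\vee_j$ to $W\otimes U^\vee_{<j}$.

\medskip

We lift it to a differential on $F:=A\otimes U^\vee$ with $(\sd-\sd_{\on{gr}})(U^\vee)\subset\fm^2F$.
Suppose that this has been done on $A\otimes U^\vee_{<j}$. Let $b$ be a basis vector of $U^\vee_j$, and put
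$z=\sd_{\on{gr}}b$. Then $\sd z\in\fm^3F$.

\medskip

The leading term of $\sd z$ lies in $\Sym^p(W)\otimes U^\vee$ for some $p\geq3$, and is a
$\sd_{\on{gr}}$-cycle. So it is the $\sd_{\on{gr}}$-boundary of an element of degree $j-1$ in
$\Sym^{p-1}(W)\otimes U^\vee_{<j}$. Subtract this element from $z$. After finitely many such corrections $z$ is a cycle,
and we define $\sd b=z$.

\medskip

The same argument with leading terms shows that $F$ is a resolution of $k$.

\sssec{Step 2: non-vanishing}

Filter $E:=\Hom_A(F,A)=\Hom_k(U^\vee,A)$ by the subspaces $E^{\geq p}=\Hom_k(U^\vee,\fm^p)$.
The differential raises the filtration by at least one. Its leading part is the differential of the
Chevalley--Eilenberg complex
$$\Hom_k(U^\vee,\Sym^p(W))=C^p(\fg,U).$$

Suppose that $H^*(\fg,U)=0$. Then every cycle in $E$ is homologous to one in $E^{\geq N+1}$.
The quasi-isomorphism $A\to\tau^{\geq-N}A$ kills $\fm^{N+1}$, so the quasi-isomorphism
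$E\to\Hom_A(F,\tau^{\geq-N}A)$ kills $E^{\geq N+1}$. Hence $\on{RHom}_A(k,A)=0$.

\medskip

But $A$ is a finite extension of shifts of $k$, so this gives $\on{RHom}_A(A,A)=0$, which is absurd.

\sssec{Step 3: vanishing}

Let $\fa\subset\fg$ be an infinite-dimensional abelian graded ideal. By the Hochschild--Serre spectral sequence it is
enough to find a graded subspace $\fb\subset\fa$ with $H^*(\fb,U)=0$. Recall that $U$ is free over the enveloping algebra
of any graded subalgebra.

\medskip

Suppose that the even part $\fb$ of $\fa$ is infinite-dimensional. For a graded subspace
$\fb_r\subset\fb$ of dimension $r$, the algebra $U(\fb_r)$ is polynomial, so $H^{<r}(\fb_r,U)=0$. Hence
$H^{<r}(\fb,U)=0$ for every $r$.

\medskip

Otherwise let $\fb$ be the odd part, with homogeneous basis $b_1,b_2,\dots$, and let $\fb_r$ be the span of
$b_1,\dots,b_r$. Free modules over the exterior algebra $U(\fb_r)$ are injective. So
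$$H^*(\fb_r,U)=H^0(\fb_r,U)=b_1\cdots b_rU,$$
which vanishes in internal degrees below $r$. In a fixed internal degree, $C^*(\fb,U)$ is thus the limit of a
tower of acyclic complexes with surjective transition maps. It is therefore acyclic.
\qed

\section{Arc spaces} \label{s:arcs}

\ssec{The main result}

\sssec{}

Every lci scheme is locally of the form $Z=\{f_1=\dots=f_c=0\}\subset\BA^n$ for a regular sequence
$f_1,\dots,f_c$. Such a $Z$ is semi-log canonical if and only if its log canonical threshold satisfies
$\lct(\BA^n,Z)=c$. This is inversion of adjunction; see \cite{EM} for normal $Z$, and \cite{dFD,EI} in general.
Only the condition on the threshold enters our proofs, so it may also be taken as the definition.

\begin{thm} \label{t:main}
Let $Z$ be a scheme of finite type over $k$ that is lci at its generic points; for instance, let $Z$ be reduced.
The following conditions are equivalent:

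\smallskip
\noindent{\em(a)} $Z$ is lci and semi-log canonical.

\smallskip
\noindent{\em(b)} $Z[t]/t^m$ is classical for every $m$.

\smallskip
\noindent{\em(c)} $Z\qqart$ is classical.

\smallskip
\noindent{\em(d)} $Z\qqart$ is eventually coconnective.
\end{thm}

\sssec{}

An arc $\gamma\in Z(k\qqart)$ is \emph{non-degenerate} if its generic point lies in the smooth locus of $Z$.
The key step towards Theorem \ref{t:main} is the following local statement.

\begin{thm} \label{t:local}
Let $Z$ be any scheme of finite type, and let $\gamma$ be a non-degenerate arc that is constant modulo $t^2$.
If the local DG ring of $Z\qqart$ at $\gamma$ is eventually coconnective, then $Z$ is lci at $\gamma(0)$.
\end{thm}

\begin{rem}
Let $Z$ be the affine closure of $G/N$ for $G=SL_4$, with $N$ a maximal unipotent subgroup. It has dimension $9$, and its
ideal in $\BA^{14}$ is minimally generated by ten quadrics, so it is not lci at the origin. Theorem \ref{t:local} applies
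to arcs through the origin that are generically in $G/N$. This is the example from the introduction.
\end{rem}

\ssec{Complete intersections}

\sssec{} \label{sss:Mustata}

Let $Z\subset\BA^n$ be cut out by a regular sequence of length $c$. Let $Z_m$ be the classical scheme underlying
$Z[t]/t^m$, and put
$$\delta_m:=\dim Z_m-m(n-c)\geq0.$$
Musta\c{t}\u{a}'s theorem \cite{Mu2} states that
$$\sup_m\,\delta_m/m=c-\lct(\BA^n,Z),$$
and that the supremum is attained at every sufficiently divisible $m$.

\medskip

The part of the next proposition that concerns finite jets is \cite[Theorem E]{DMO}.

\begin{prop} \label{p:lci}
If $\lct(\BA^n,Z)=c$, then $Z$ is generically smooth and all the $Z[t]/t^m$ are classical. Otherwise $Z\qqart$ is not
eventually coconnective.
\end{prop}

\begin{proof}
Take for $\CR$ the Koszul complex. Then $\CR_m$ is the Koszul complex on $cm$ polynomials in $nm$ variables, and its top
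non-zero homology lies in degree $\delta_m$. If $\lct=c$, then every $\delta_m$ is zero. Moreover
$\delta_2=0$ says that the tangent space has dimension $n-c$ generically.

If $\lct<c$, the $\delta_m$ are unbounded. So it suffices to show that $\pi_i(\CR_m)\neq0$ implies
$\pi_i(\CR_\infty)\neq0$. We pass from $\CR_m$ to $\CR_{m+1}$ by adjoining variables and then taking cones of multiplication
by elements $f$ of positive weight. At each cone, $\pi_i/f\pi_i$ embeds into the new $\pi_i$, so the part of lowest
weight survives.

Thus if $\pi_i(\CR_m)$ is non-zero in weight $w$, then every later $\pi_i(\CR_{m'})$ is non-zero in some weight $\leq w$.
In these weights $\CR_{m'}=\CR_\infty$ as soon as $m'>w$.
\end{proof}

\sssec{Proof of Theorem \ref{t:main}}

We may assume that $k$ is algebraically closed. Proposition \ref{p:lci} gives (a)$\Rightarrow$(b). Since $\CR_\infty$
is the union of the $\CR_m$, we have (b)$\Rightarrow$(c), and (c)$\Rightarrow$(d) is clear.

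\medskip

Assume (d). Proposition \ref{p:lci} shows that the lci locus of $Z$, which is open and dense, is semi-log canonical
and generically smooth. So the smooth locus of $Z$ is dense.

\medskip

Let $z$ be a singular closed point. Choose an irreducible curve through $z$ that meets the smooth locus, parametrize a branch
of it at $z$, and replace $t$ by $t^2$. The result is an arc to which Theorem \ref{t:local} applies. Hence $Z$ is lci
everywhere, and (a) follows.
\qed

\ssec{Proof of Theorem \ref{t:local}}

We may take $Z$ affine, and we use the notation of Sect.~\ref{s:models}. Put $O=k\qqart$.

\sssec{Step 0: coordinates and vector fields}

Let $\fp\subset R$ be the kernel of $\gamma:R\to O$. Since $Z$ is smooth at $\fp$, after renumbering the module
$(\Omega_R)_\fp$ is free on $dx_1,\dots,dx_d$ for some $d$. This has two consequences.

\medskip

First, there are $h\in k[x]$ with $h(\gamma)\neq0$ and derivations $\xi_1,\dots,\xi_d$ of $R$ such that
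$$\xi_a(x_{a'})=h\cdot\delta_{aa'},\qquad 1\leq a,a'\leq d.$$
Lift the $\xi_a$ to derivations of $k[x]$ that satisfy the same formulas. Since $\CR$ is a resolution, they extend,
by induction on the generators, to degree zero derivations of $\CR$ that commute with $\sd$.

\medskip

Second, there are $f_1,\dots,f_{n-d}\in I$ whose Jacobian matrix $D$ with respect to $x_{d+1},\dots,x_n$
satisfies $\det D(\gamma)\neq0$.

\medskip

Let $e$ and $e'$ be the orders of $h(\gamma)$ and $\det D(\gamma)$. Fix $m>\max(e,e')$.

\sssec{Step 1: two slices}

Let $B$ be the quotient of $\CR_\infty$ by the relations
$$x_a(t)\equiv\gamma_a(t)\bmod t^{m+e}\quad(a\leq d),\qquad
x_a(t)\equiv\gamma_a(t)\bmod t^m\quad(a>d).$$
Over $B$ we write $x_a(t)=\gamma_a(t)+t^{m+e}u_a(t)$ for $a\leq d$, and
$x_a(t)=\gamma_a(t)+t^my_a(t)$ for $a>d$. Let $A$ be the quotient of $B$ by all coefficients of $u_1,\dots,u_d$.

\medskip

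We obtained $B$ by giving values to \emph{finitely many} free generators. So $B$ is quasi-isomorphic to a
finite Koszul complex over $\CR_\infty$. The hypothesis of the theorem then implies that the localization
$B_\gamma$ is eventually coconnective. No such argument applies to $A$, and the next two steps deal with this.

\sssec{Step 2: the algebra $\pi_0(A)$ is $k$}

In $\pi_0(A)\qqart$ we have
$$0=f(x(t))=t^mD(\gamma)\,y+t^{2m}Q(y),$$
where $Q$ is a tuple of polynomials over $O$ without constant or linear terms. Multiply by the adjugate of
$D(\gamma)$ and cancel $t^{m+e'}$. We get $y=t^{m-e'}Q'(y)$, with $Q'$ of the same kind. So $y$ is divisible by every power of $t$,
and $y=0$.

\medskip

The coefficients of $y$ generate $\pi_0(A)$, and $\gamma$ defines a map $A\to k$. Hence $\pi_0(A)=k$. In particular
$A\to A_\gamma$ is a quasi-isomorphism.

\sssec{Step 3: $A$ is a retract of $B$}

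Let $\rho:\CR\to B\qqart$ be the universal arc. For $b=(b_1,\dots,b_d)\in B_0\qqart^d$ define
$$\rho_b(r)=\sum_{l\geq0}\frac{t^{ml}}{l!}\sum_{a_1,\dots,a_l}b_{a_1}\cdots b_{a_l}\,
\rho(\xi_{a_1}\cdots\xi_{a_l}r).$$
This is a map of DG algebras. Indeed, it is the homomorphism
$\exp(\sum s_a\xi_a):\CR\to\CR[\![s_1,\dots,s_d]\!]$ followed by $\rho$ and the substitution $s_a=t^mb_a$.
Note that $\rho_b\equiv\rho$ modulo $t^m$.

\medskip

Since $\rho(h)\equiv h(\gamma)$ modulo $t^m$, we have $\rho(h)=t^ew$ for a unit $w\in B_0\qqart$. For $a\leq d$ we find
$$\rho_b(x_a)=\gamma_a+t^{m+e}\bigl(u_a+wb_a+t^{m-e}P_a(b)\bigr),$$
where $P_a$ is a $t$-adically convergent series in $b$ without constant or linear terms. As $m>e$, the map
$b\mapsto-w^{-1}(u+t^{m-e}P(b))$ is a $t$-adic contraction. Let $b$ be its fixed point.

\medskip

Then $\rho_b$ satisfies the relations that define $A$, so it is classified by a map $A\to B$.
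The image of $b$ in $A_0\qqart^d$ is the fixed point for $u=0$, which is zero. Hence $A\to B\to A$ is the identity.

\medskip

It follows that the quasi-isomorphism $A\to A_\gamma$ factors through $B_\gamma$. Therefore $A$ is eventually
coconnective.

\sssec{Step 4: the Lie algebra of the slice}

The algebra $A$ is semi-free on the coefficients of the $y_a(t)$ and of the $v(t)$ with $v$ of positive degree.
It is augmented by $\gamma$. Consider the pull-back of the tangent complex of $Z$,
$$T_\gamma:=\on{Der}(\CR,O)=\Hom_k(V,O),$$
which is a complex of finite free $O$-modules.

\medskip

A linear functional on the coefficients of $v(t)$ is the same as an element of $O$. This identifies $T(A)$ with the
subcomplex of $T_\gamma$ obtained by replacing $T^0_\gamma=O^n$ by $0\oplus t^mO^{n-d}$. The pairing on $T(A)$ is
given by the quadratic terms in the Taylor expansions of the elements $\sd v$ at $\gamma$. So it is $O$-bilinear, and
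$\fg:=\fg(A)$ is a Lie algebra over $O$. Moreover
$$\fg^{i+1}=H^i(T_\gamma)\quad\text{for }i\geq2.$$

By Step 0, the projection $T_\gamma[t^{-1}]\to k\ppart^d$ to the first $d$ coordinates in degree zero is a quasi-isomorphism.
Its kernel is $T(A)[t^{-1}]$. Hence every $\fg^i$ is an $O$-module of finite length.

\medskip

Now put
$$\fa:=t\fg\cap\ker(t:\fg\to\fg).$$
This is a graded ideal. It is abelian, because $[tp,q]=[p,tq]=0$ for $q\in\fa$. By Steps 2 and 3,
Theorem \ref{t:ideal} applies, so $\fa^i=0$ for $i\gg0$. Since $t$ is nilpotent on $\fg^i$, we conclude that
\begin{equation} \label{e:killed}
t\cdot H^i(T_\gamma)=0\quad\text{for }i\gg0.
\end{equation}

\sssec{Step 5: conclusion}

Over the discrete valuation ring $O$, the complex $T_\gamma$ is a direct sum of shifts of $O$ and of the complexes
$O\overset{t^c}\to O$, $c\geq0$. By \eqref{e:killed} and the generic smoothness along $\gamma$, only the latter complexes
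with $c\leq1$ occur in high degrees.

\medskip

Let $T_z=\on{Der}(\CR,k)$ be the tangent complex at $z=\gamma(0)$. As $\gamma$ is constant modulo $t^2$,
$$T_\gamma/t^2T_\gamma\simeq T_z\otimes k[t]/t^2.$$
The cohomology of this complex is free over $k[t]/t^2$, so the value $c=1$ never occurs. It follows that $H^i(T_z)=0$
for $i\gg0$.

\medskip

These groups are the Andr\'e--Quillen cohomology of $\CO_{Z,z}$ with coefficients in the residue field. By the theorem of
Avramov and Halperin (\cite{AH}, see also \cite{Av}), their vanishing in all high degrees implies that $\CO_{Z,z}$ is
a complete intersection.
\qed

\section{Loop spaces of singular schemes} \label{s:singular loops}

\ssec{The results}

\sssec{}

Theorem \ref{t:main} and Proposition \ref{p:loops to arcs} give:

\begin{cor}
Let $Z$ be a reduced affine scheme of finite type. If $Z\ppart$ is weakly $n$-coconnective for some $n$, then $Z$ is lci and
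semi-log canonical.
\end{cor}

\sssec{}

To see that the converse fails, consider the fiber square of the pinch point over its singular line:
$$Z'=\{x^2=\lambda y^2,\ \ x'^2=\lambda y'^2\}\subset\BA^5.$$
Let $\tau$ be the coordinate on $\BG_m$, and let $Z\subset Z'\times\BG_m$ be the affine open subset where
$\lambda\neq\tau$.

\begin{thm} \label{t:example} \hfill

\smallskip
\noindent{\em(a)} The schemes $Z'\times\BG_m$ and $Z$ are lci and semi-log canonical, and the loop space of $Z'\times\BG_m$
is classical.

\smallskip
\noindent{\em(b)} The loop space $Z\ppart$ is not weakly classical.
\end{thm}

\sssec{Proof of Theorem \ref{t:example}(a)}

Fix $\lambda\in k[t]/t^m$ of order $l\leq m$, with $k$ algebraically closed. We claim that the solutions $(x,y)$ of
$x^2=\lambda y^2$ in $k[t]/t^m$ have codimension at least $m-l/2$.

\medskip

If $l=2a<m$, write $\lambda=t^{2a}w^2$. The equation says that $x=t^a\tilde x$ and that
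$(\tilde x-wy)(\tilde x+wy)\equiv0$ modulo $t^{m-2a}$. These conditions have codimension $a+(m-2a)$. If $l$ is odd or $l=m$,
then both sides of the equation vanish, which has codimension $\lceil m/2\rceil+\lceil(m-l)/2\rceil$.
This proves the claim.

\medskip

So the jets of $Z'$ have codimension at least $l+2(m-l/2)=2m$. By Sect.~\ref{sss:Mustata} and
Proposition \ref{p:lci}, the scheme $Z'$ is semi-log canonical and $Z'\qqart$ is classical.

\medskip

Give $x,x',\lambda$ weight $2$, give $y,y'$ weight $1$, and give the two Koszul generators weight $4$. The multiples $M$ of this
weight function are admissible and cofinal. By homogeneity each such $\CR^M$ is isomorphic to $\CR_\infty$.
So $Z'\ppart$ is classical, by \eqref{e:loops}. Finally, $\BG_m\ppart$ is classical
(\cite[Theorem 9.3.5]{GR}, or Corollary \ref{c:conj} below), and hence so is the product.
\qed

\ssec{Orders of nilpotence}

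All rings in this subsection are classical.

\sssec{}

Let $\Lambda$ be the local ring of $k[g]$ at $g=0$. Let $C$ be the universal $\Lambda$-algebra with two series
$x,y\in C\qqart$ such that
\begin{equation} \label{e:Pell}
x^2=t(t+g)y^2.
\end{equation}
For $e\geq0$ put $C_e=C[y_e^{-1}]$. This ring is non-zero, as the solution $g=0$, $y=t^e$, $x=t^{e+1}$ shows.
Let $n_e\geq1$ be the order of nilpotence of $g$ in $C_e$, and set $n(e)=\max(n_0,\dots,n_e)$.

\medskip

The mechanism behind Theorem \ref{t:example}(b) is this. Allowing more poles only shifts $e$ by a constant, whereas
killing a certain $\Tor$ class would require $n(e)$ to double. The next proposition rules that out.

\begin{prop} \label{p:growth}
We have $n(e)\leq(e+2)(2e+2)$.
\end{prop}

We first prove a lemma.

\begin{lem} \label{l:content}
Let $u,v\in A\ppart$ satisfy $uv=0$. Assume that $v_j$ is nilpotent for $j<0$, and that $v_0,\dots,v_r$ generate the unit ideal.
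Then the ideal $J$ generated by the coefficients of $u$ satisfies $J^{r+1}=0$.
\end{lem}

\begin{proof}
We use induction on $r$, starting from $r=-1$, where $A=0$. We may assume that $A$ is local and, by the induction hypothesis,
that $v_r$ is a unit. Let $\fq$ be the ideal generated by the finitely many non-zero $v_j$ with $j<r$.

Write $v=v'+t^rw$, where $v'$ is a Laurent polynomial with coefficients in $\fq$ and $w\in A\qqart^\times$. Then
$u=-t^{-r}w^{-1}v'u$, so $J=\fq J$.

By induction, $J^r$ vanishes after inverting any one of the generators of $\fq$. So each element of $J^r$ is killed by some
power $\fq^N$. It therefore kills $J=\fq^NJ$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:growth}]
Let $A$ be a local ring of $C_e$. Over a field, a solution of \eqref{e:Pell} with $y\neq0$ has $g=0$, because otherwise the two
sides have orders of different parity. So $g$ is nilpotent in $A$, and
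$$\sigma:=t(1+g/t)^{1/2}=t+\frac g2-\frac{g^2}{8t}+\cdots$$
is a Laurent polynomial with $\sigma^2=t(t+g)$.

Put $u=x-\sigma y$ and $v=x+\sigma y$. Over the residue field, $v-u=2ty$ has order at most $e+1$. So, after changing the sign of $x$
if necessary, Lemma \ref{l:content} applies with $r=e+1$. It gives $J^{e+2}=0$.

Over $A/J$ the series $\sigma y=x$ has no pole. Consider
$$\epsilon:=2t+g-2\sigma=\frac{g^2}{4t}\,\bigl(1+\tfrac gt\,p(\tfrac gt)\bigr),$$
where $p$ is a polynomial. Since $\epsilon^{e+1}\in A[t]+A[t]\sigma$, the series $\epsilon^{e+1}y$ has no pole over $A/J$.
Its coefficient of $t^{-1}$ is $(g^2/4)^{e+1}(y_e+ga)$ for some $a\in A$, and $y_e+ga$ is a unit.
Hence $g^{2e+2}\in J$.
\end{proof}

\sssec{}

Next we show that a nilpotent perturbation of the coefficient $t(t+g)$ costs only a bounded shift of $e$.

\begin{lem} \label{l:shift}
Let $\tau,c,x,y\in A\ppart$ satisfy $x^2=\tau cy^2$. Assume that $\tau_j$ for $j\leq0$ and $c_j$ for $j<0$ are nilpotent, and that
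$\tau_1$ and $c_1$ are units. Then there is $r\geq0$ such that
$$c_0^{\,n(e+r)}=0\ \text{ in }A[y_e^{-1}]\quad\text{for all }e\geq0.$$
\end{lem}

\begin{proof}
Put $s=c-c_0$. Modulo a nilpotent ideal of $A$, the series $s$ is a formal coordinate. Filtering by powers of that ideal, we get
$A\ppart=A\ppars$.

We have $\tau=sw$, where $w\in A\ppars$ has nilpotent polar part and invertible constant term. After adjoining a square root of
that term, which is faithfully flat, $w$ has a square root. Then $\tilde y=w^{1/2}y$ satisfies
$x^2=s(s+c_0)\tilde y^2$.

Choose $r$ such that $s^rx$ and $s^r\tilde y$ lie in $A\qqars$. Consider a prime at which $y_e$ is invertible. Over its residue
field, $s^r\tilde y$ is non-zero of order at most $e+r$. In particular $c_0$ lies in this prime, by parity of orders. So the local ring at this prime
receives a map from some $C_j$, $j\leq e+r$, with $g\mapsto c_0$.
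\end{proof}

\ssec{Proof of Theorem \ref{t:example}(b)}

\sssec{Step 1: a test object}

In the coordinate $c=\lambda/\tau$ we have $Z=X\times_\Sigma X$, where
$$\Sigma=\{(\tau,c):\tau\neq0,\ c\neq1\},\qquad X=\{x^2=\tau cy^2\}\subset\Sigma\times\BA^2.$$
Let $\CB$ be a semi-free resolution of $\CO(\Sigma)$ with $\tau,c$ among its generators, and let $\CA=\CB[x,y,\theta]$ with
$\sd\theta=x^2-\tau cy^2$. Then $\CA\otimes_\CB\CA$ resolves $\CO(Z)$. So, by Sect.~\ref{sss:loops},
$$Z\ppart\simeq\colim_M\,\Spec(\CA^M\otimes_{\CB^M}\CA^M),$$
and $\CA^M$ is semi-free over $\CB^M$.

\medskip

The loop $\tau=t$, $c=t+g$ and the universal solution of \eqref{e:Pell} give compatible maps
$\CB^M\to\Lambda$ and $\CA^M\to C$ for large $M$. We obtain
\begin{equation} \label{e:test}
\pi_1(\CA^M\otimes_{\CB^M}\CA^M)\to\Tor_1^\Lambda(C,C).
\end{equation}
By Lemma \ref{l:prozero} it suffices to show that \eqref{e:test} is non-zero for every large $M$. Fix $M$, and regard $\CB^M$
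as an algebra over $k[g]$ via $g\mapsto c_0$.

\sssec{Step 2: a torsion element}

The series $\tau$ and $c-1$ are units in $\pi_0(\CA^M)\ppart$, so their orders are locally constant functions on
$\Spec(\pi_0(\CA^M))$. Let $\iota$ be the idempotent of the locus where these orders are $1$ and $0$. The element
$\iota c_1$ maps to $1\in C$, and Lemma \ref{l:shift} applies to $\pi_0(\CA^M)[(\iota c_1)^{-1}]$. Let $r$ be the resulting constant.

\medskip

By Proposition \ref{p:growth} there is $e_1$ with $n(e_1+r)<2n(e_1)$. Choose $e\leq e_1$ with $n_e=n(e_1)$, and put
$N=n(e+r)$. Then
$$n_e\leq N<2n_e.$$
For large $p$, the element $a=(\iota c_1y_e)^p\in\pi_0(\CA^M)$ is killed by $g^N$. Its image in $C_e$ is a unit.

\sssec{Step 3: a class that survives}

The element $a$ extends to a map $k[g]/g^N\to\CA^M$ in the derived category of $k[g]$-modules. The derived tensor square of
this map gives
$$\Tor_1^{k[g]}(k[g]/g^N,k[g]/g^N)\to\pi_1(\CA^M\otimes_{\CB^M}\CA^M)\to\Tor_1^{k[g]}(C_e,C_e),$$
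where the second arrow factors through \eqref{e:test}. The composite is induced by the map of ordinary modules
$$k[g]/g^N\twoheadrightarrow k[g]/g^{n_e}\overset{a}\hookrightarrow C_e.$$

On $\Tor_1$, the surjection induces the map $k[g]/g^N\to k[g]/g^{n_e}$ of multiplication by $g^{N-n_e}$. This is non-zero,
because $N<2n_e$. The injection induces an injection, because $\Tor_1$ over a principal ideal domain is left exact in each variable.
Hence \eqref{e:test} is non-zero.
\qed

\section{Smooth D-schemes} \label{s:D}

We now turn to spaces cut out by differential equations. We show that in the smooth case they are retracts of formal
completions along \emph{finitely many} equations. The Noetherian results of \cite{GR} can then be applied.

\ssec{The statement}

\sssec{}

Let $K$ be a regular Noetherian $k$-algebra with commuting $k$-linear derivations $\partial_1,\dots,\partial_q$. The
cases of interest are functions on a smooth affine variety with \'etale coordinates, and $k\ppart$ with $\partial_t$.

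\medskip

Let $P=K[\partial^\alpha u_1,\dots,\partial^\alpha u_n]$ be the ring of differential polynomials. Let $R=P/I$, where $I$ is generated as a
differential ideal by a finite tuple $g=(g_1,\dots,g_r)$. Following \cite{BD}, we call $R$ \emph{smooth} if maps from $R$ lift along
square-zero extensions of ordinary differential $K$-algebras.

\medskip

For $K=k\ppart$, let $\CL(A)$ be the space of maps $R\to A\ppart$ in the $\infty$-category of connective DG algebras over $K$ with a
derivation extending $\partial_t$. The prestack $\CL$ is the derived space of solutions on the punctured disc.

\begin{thm} \label{t:D}
Let $R$ be smooth.

\smallskip
\noindent{\em(a)} $R$ is reduced and flat over $K$, and its cotangent complex $L_{R/K}$ is the projective module $\Omega_{R/K}$
placed in degree zero.

\smallskip
\noindent{\em(b)} For $K=k\ppart$, the prestack $\CL$ is classical.
\end{thm}

\begin{cor} \label{c:conj}
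If $Z$ is a smooth affine scheme over $k$, or over $k\ppart$, then $Z\ppart$ is classical.
\end{cor}

\begin{proof}
Take for $R$ the free differential algebra on functions on $Z$ over $k\ppart$. It is smooth and finitely presented.
As $Z$ is locally \'etale over affine space, $R$ is also the free object in the derived sense. So $\CL=Z\ppart$.
\end{proof}

\sssec{} \label{sss:AR}

We use the following fact. Let $P_0$ be a Noetherian $k$-algebra and $J\subset P_0$ an ideal. Then the derived formal completion of
$\Spec(P_0)$ along $J$ is the colimit of the schemes $\Spec(P_0/J^N)$ in prestacks. This is the affine case of
\cite[Proposition 6.8.2]{GR}, as established in its proof. Multiplying by an affine space, we see that the same holds for a
polynomial ring over $P_0$ in any number of variables.

\ssec{Newton's method}

\sssec{}

Smoothness provides a section of $P/I^2\to R$. Lift it to a differential $K$-algebra endomorphism $\Phi$ of $P$. Then there are finite identities
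\begin{equation} \label{e:Newton}
\Phi(u_i)-u_i=\sum a\cdot\partial^\alpha g_l,\qquad
\Phi(g_i)=\sum b\cdot\partial^\alpha g_l\cdot\partial^\beta g_{l'},
\end{equation}
with various $a,b\in P$. For a differential $K$-algebra $E$, we regard $\Phi$ as a map $E^n\to E^n$. It fixes every zero of $g$.

\medskip

The section also exhibits $\Omega_{R/K}$ as a retract of $\Omega_{P/K}\otimes_PR$. So $\Omega_{R/K}$ is projective over the ring $R[\partial]$
of differential operators.

\sssec{}

Suppose that $E$ is complete and separated with respect to an order function $\nu$ with
$$\nu(x+y)\geq\min(\nu(x),\nu(y)),\quad\nu(xy)\geq\nu(x)+\nu(y),\quad\nu(\partial_ix)\geq\nu(x)-1.$$
Assume that the finitely many elements of $K$ that occur in \eqref{e:Newton} have $\nu\geq-c$. For a tuple, $\nu$ means the minimum over its
entries.

\begin{lem} \label{l:Newton}
For every $M\geq0$ there is $p(M)\geq1$, depending only on $M$, $c$ and the identities \eqref{e:Newton}, with the following property. If
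$\nu(u)\geq-M$ and $\nu(g(u))\geq p(M)$, then all the iterates $\Phi^j(u)$ have $\nu\geq-M$, and they converge to a zero of $g$.
\end{lem}

\begin{proof}
By \eqref{e:Newton} there is a constant $C\geq0$ such that $\nu(u)\geq-M$ implies
$$\nu(\Phi(u)-u)\geq\nu(g(u))-C,\qquad\nu(g(\Phi(u)))\geq2\nu(g(u))-C.$$
Take $p(M)=C+1$. The hypotheses are then preserved by $\Phi$, and $\nu(g(u))$ increases at each step.
\end{proof}

\ssec{Proof of Theorem \ref{t:D}(a)}

\sssec{Step 1: a retraction}

Let $p=p(0)$ for $c=0$. Let $J\subset P$ be the ordinary ideal generated by the $\partial^\alpha g_l$ with $|\alpha|<p$. It is generated inside
a polynomial subring $P_0$ in finitely many of the variables.

\medskip

Put $S=P/J^N$, $\fn=JS$ and $E=S[\![s_1,\dots,s_q]\!]$, with the derivations $\partial/\partial s_i$. Taylor expansion,
$f\mapsto\sum(\partial^\alpha f)s^\alpha/\alpha!$, is a map of differential rings $P\to E$. It makes $E$ a differential $K$-algebra
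with a point $u\in E^n$. Define
$$\nu\Bigl(\sum a_\alpha s^\alpha\Bigr)=\min_\alpha\,\bigl(|\alpha|+p\cdot\ord_\fn(a_\alpha)\bigr).$$
Since $\fn$ is nilpotent, $\nu$ defines the $s$-adic topology. We have $\nu\geq0$ on $E$ and $\nu(g(u))\geq p$.

\medskip

Lemma \ref{l:Newton} produces a zero of $g$ in $E^n$, that is, a map $R\to E$. Setting $s=0$, we obtain maps of $K$-algebras
$$R\to P/J^N,$$
compatible as $N$ varies. Over the quotient $R$ of $S$, the point $u$ is already a zero of $g$. So the composite
$R\to P/J^N\to R$ is the identity.

\sssec{Step 2: consequences}

Thus $R$ is a retract of $\widehat P=\lim P/J^N$. This ring is the completion of a free module over the Noetherian ring $P_0$, so it is
flat over $P_0$ and over $K$. It embeds into a formal power series ring over the regular ring $\widehat P_0$, so it is reduced.
Both properties pass to $R$.

\medskip

By Sect.~\ref{sss:AR}, the maps of Step 1 exhibit $\Spec(R)$ as a retract, over $K$, of the \emph{derived} formal completion of $\Spec(P)$
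along $J$. This completion has the same cotangent spaces as $\Spec(P)$. Hence $L_{R/K}$ is a retract of the free module
$\Omega_{P/K}\otimes_PR$.
\qed

\ssec{Proof of Theorem \ref{t:D}(b)}

\sssec{Step 1: a classical neighborhood}

Write $\CV=\BA^n\ppart$ as the colimit of the affine spaces $\CV_M$ of series with poles of order $\leq M$. Let $c$ bound the pole orders of
the coefficients in \eqref{e:Newton}. Let $W_m\subset\CV_m$ be the locus where $g(u)$ has order at least $p(m)$. For $M\geq m$, it is
cut out in $\CV_M$ by finitely many equations.

\medskip

Let $\CW$ be the colimit over $M$ of the formal completions of $\CV_M$ along $W_0\cup\dots\cup W_M$. It is classical, by Sect.~\ref{sss:AR}.
For every $A$, the space $\CW(A)$ is a union of connected components of $\CV(A)$, and the map $\CL\to\CV$ factors through $\CW$.

\sssec{Step 2: a map back to $\CL$}

Let $A$ be classical and $u\in\CW(A)$. We claim that the $\Phi^j(u)$ converge to a zero of $g$.

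\medskip

For some $M$, the finitely generated ideals $\fa_0,\dots,\fa_M\subset A$ of the preimages of $W_0,\dots,W_M$ have nilpotent product. So
their intersection $\fn$ is nilpotent. Apply Lemma \ref{l:Newton} to each ring $(A/\fa_m)\ppart$. It follows that some iterate $u'$ satisfies
$\ord(u')\geq-M$ and $\ord(g(u'))\geq p(M)$ over $A/\fn$.

\medskip

The same inequalities then hold over $A$ for the order function
$$\nu\Bigl(\sum a_it^i\Bigr)=\min_i\,\bigl(i+L\cdot\ord_\fn(a_i)\bigr),$$
provided that $L$ is large. This function defines the $t$-adic topology, so Lemma \ref{l:Newton} proves the claim.

\medskip

Taking the limit is natural in $A$. As $\CW$ is classical, it defines a map of prestacks $\CW\to\CL$. The composite
$$\psi:\CL\to\CW\to\CL$$
is the identity on classical rings.

\sssec{Step 3: $\psi$ is an isomorphism}

We argue as in \cite[Proposition 9.1.4]{GR}. The functor $A\mapsto A\ppart$ commutes with truncations. So $\CL$ preserves the limit of the
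Postnikov tower of $A$, and also the pull-back squares that express each stage of the tower as a square-zero extension of the previous one.
It therefore suffices to check that $\psi$ is an isomorphism on $A_0\oplus F[i]$, for $A_0$ classical, $F$ an ordinary $A_0$-module and $i>0$.

\medskip

Semi-free differential algebras are semi-free over $K$. So the cotangent complex of $R$ as a differential algebra is $L_{R/K}$ with its action of
$\partial$. By part (a) this is $\Omega_{R/K}$, which is projective over $R[\partial]$. Hence each fiber of
$\CL(A_0\oplus F[i])\to\CL(A_0)$ is an Eilenberg--MacLane space, with homotopy group
$$\Hom_{R[\partial]}(\Omega_{R/K},F\ppart)$$
in degree $i$. Its $i$-fold loop space is naturally the corresponding fiber for the classical ring $A_0\oplus F$, on which $\psi$ is the identity.

\medskip

So $\psi$ is an isomorphism. Then $\CL$ is a retract of $\CW$, and is therefore classical.
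\qed

\end{document}
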